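\documentclass[twoside]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\newcommand{\mh}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\bg}{\mathbf g}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{center}
\huge Periodic cyclic homology of hyperbolic groups and
their Schwartz completions\\[1cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{minipage}{12cm}
\textbf{Abstract.}
For every hyperbolic group, the group algebra and the algebra of rapidly
decreasing $\ell^2$-functions have the same periodic cyclic homology. This is
also true for the fundamental groups of compact special cube complexes.
\end{minipage}
\\[1cm]

\noindent
The Fourier transform turns the group algebra of $\mh Z^d$ into the regular
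functions on $(\mh C^\times)^d$, and the Schwartz space $\mc S(\mh Z^d)$ into
the smooth functions on the compact torus. By \cite{HKR,Con} the periodic
cyclic homology of either algebra is the De Rham cohomology of that torus, and
the inclusion induces an isomorphism
\begin{equation}\label{eq:torus}
HP_*(\mh C[\mh Z^d]) \to HP_*(\mc S(\mh Z^d)).
\end{equation}
Such a comparison is valuable because the left side can be computed by algebra,
while the Schwartz algebra has the $K$-theory of the $C^*$-completion. Baum,
Higson and Plymen conjectured its analogue for reductive $p$-adic groups
\cite[Conjecture 8.9]{BHP}. Solleveld treated affine Hecke algebras in
\cite{Sol1} and settled the conjecture in \cite{Sol2}:

\begin{thm}\label{thm:sol}
Let $\mc H$ be an affine Hecke algebra with positive parameters, or the Hecke
algebra of a reductive $p$-adic group. The inclusion of $\mc H$ in its Schwartz
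completion induces an isomorphism on periodic cyclic homology.
\end{thm}

The proofs compare the two algebras over their spectra, one stratum at a time.
One would like to know whether the phenomenon survives when there is no usable
spectrum. The basic test case is a finitely generated discrete group $\Gamma$,
with word length $|\cdot|$. Its Hecke algebra is $\mh C[\Gamma]$, and its
Schwartz space is
\[
\mc S(\Gamma) = \Big\{ f : \Gamma \to \mh C \; : \;
\|f\|_s^2 = \sum_{g} |f(g)|^2 (1+|g|)^{2s} < \infty \text{ for all } s \geq 0 \Big\}.
\]
Hyperbolic groups have the property of rapid decay \cite{Jol1,Har}. Hence
$\mc S(\Gamma)$ is a Fr\'echet algebra, and it has the same $K$-theory as
$C_r^*(\Gamma)$ \cite{Jol2}.

Connes and Moscovici \cite{CM} extended the group cocycles of a hyperbolic group
to $\mc S(\Gamma)$. That accounts for one direct summand of
$HP_*(\mc S(\Gamma))$, the one attached to the identity element. Later work on
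the remaining part changes either the group or the algebra. Ji \cite{Ji} studied
groups of polynomial growth. Meyer \cite{Mey} and Ji, Ogle and Ramsey \cite{JOR}
use the $\ell^1$-version of the Schwartz algebra, which for a nonelementary
hyperbolic group is not holomorphically closed in $C_r^*(\Gamma)$. Puschnigg
\cite{Pus1,Pus2} works with local cyclic homology, and constructs other
subalgebras of $C_r^*(\Gamma)$ to which the traces of $\mh C[\Gamma]$ extend;
see also \cite{CWXY}, and \cite{NPRS} for right-angled Hecke algebras. To our
knowledge $HP_*(\mc S(\Gamma))$ itself has not been determined. We will prove

\begin{thm}\label{thm:main}
Let $\Gamma$ be a hyperbolic group. The inclusion
$\mh C[\Gamma] \to \mc S(\Gamma)$ induces an isomorphism on periodic cyclic
homology. Consequently
\begin{equation}\label{eq:value}
HP_j(\mc S(\Gamma)) \cong \bigoplus_{[\gamma]} \;
\bigoplus_{k \equiv j \ \mr{mod}\ 2} H_k(Z_\Gamma(\gamma); \mh C),
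\end{equation}
where $[\gamma]$ runs through the conjugacy classes of elements of finite order.
\end{thm}

Here $\Gamma$ may have torsion, and it may have property (T). The method also
reaches groups that contain flats.

\begin{thm}\label{thm:special}
Let $\Gamma$ be a finitely generated undistorted subgroup of a right-angled Artin
group, which acts properly and cocompactly by isometries on a CAT(0) space. Then
$HP_*(\mh C[\Gamma]) \to HP_*(\mc S(\Gamma))$ is an isomorphism, and both sides
are the $\mh Z/2\mh Z$-graded homology of $\Gamma$ with complex coefficients.
\end{thm}

This covers the fundamental groups of compact special cube complexes \cite{HW1},
and a subgroup of finite index in every finitely generated Coxeter group
\cite{HW2}. Let us record two consequences of Theorem \ref{thm:main}.

\begin{cor}\label{cor:main}
Let $\Gamma$ be a hyperbolic group.
\begin{enumerate}
\item[a)] Restriction is an isomorphism from the continuous periodic cyclic
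cohomology of $\mc S(\Gamma)$ to $HP^*(\mh C[\Gamma])$.
\item[b)] The graded vector spaces $HP_*(\mc S(\Gamma))$ and
$K_*(C_r^*(\Gamma)) \otimes_{\mh Z} \mh C$ are isomorphic.
\end{enumerate}
\end{cor}

For instance, take $\gamma$ of order two in $\mh Z/2 * \mh Z/3$. Its conjugacy
class grows exponentially, so summation over that class is a trace on
$\mh C[\Gamma]$ which is not continuous on $\mc S(\Gamma)$. Still, by part a), its
periodic class is represented by a continuous cocycle. This example shows why
Theorem \ref{thm:main} cannot be obtained by extending Hochschild cocycles. Our
arguments leave open the case of lattices of higher rank, and that of non-affine
Hecke algebras with parameters $q \neq 1$.

The plan is to divide the cyclic complex of $\mc S(\Gamma)$ by its
$\ell^1$-version, and to show that the periodicity operator vanishes on the
quotient. We do so by distributing a unit of mass over the sides of each cyclic
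chain. For elements of infinite order this is the familiar vanishing of an Euler
class \cite{Bur,Nis}. For elements of finite order it is possible only modulo
$\ell^1$. The analytic difficulty is that a bounded function of several variables
need not act on a projective tensor product of Hilbert spaces. We overcome it by
computing our functions with very little communication between the variables.
The link between communication and multiplier norms comes from complexity theory,
see \cite{HHH}, and in two variables our estimates are close to those of Ozawa
\cite{Oza}.
\\[2mm]

We fix some notations. Put $d(x,y) = |x^{-1}y|$ and
$(x|y)_z = \frac12 (d(x,z)+d(y,z)-d(x,y))$. Rapid decay means that for some $s_0$
\begin{equation}\label{eq:RD}
\|f * f'\|_0 \leq \mr{const}\cdot \|f\|_{s_0} \|f'\|_0 .
\end{equation}
It implies $\|f*f'\|_s \leq \mr{const}\cdot \|f\|_{s+s_0} \|f'\|_s$. Let
$\mc S_1(\Gamma) \subset \mc S(\Gamma)$ be the algebra defined by the weighted
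$\ell^1$-norms. We will compare three cyclic vector spaces
\[
F_n = \mh C[\Gamma]^{\otimes (n+1)} \quad \subset \quad
A_n = \mc S_1(\Gamma)^{\hat\otimes (n+1)} \quad \subset \quad
C_n = \mc S(\Gamma)^{\hat\otimes (n+1)},
\]
where $\hat\otimes$ is the completed projective tensor product. The projective
tensor norms on $C_n$ are again called $\|\cdot\|_s$. Truncation to large balls
converges pointwise to the identity of $C_n$. So $F_n$ is dense, and we can regard
the elements of $C_n$ as functions of a tuple
$\bg = (g_0,\ldots,g_n) \in \Gamma^{n+1}$. To such a tuple we attach its size, its
product and its vertices:
\[
L = 2 + \sum_i |g_i|, \qquad g = g_0 \cdots g_n, \qquad
x_0 = 1, \quad x_{i+1} = x_i g_i \quad (0 \leq i \leq n).
\]
We extend the vertices by $x_{i+n+1} = g x_i$. The space $A_n$ consists of the $c$
with $\sum_\bg |c(\bg)| L^s < \infty$ for all $s$. The cyclic operator is
$t\bg = (g_n,g_0,\ldots,g_{n-1})$, the face $d_i$ multiplies $g_i$ and $g_{i+1}$
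for $i<n$, and $d_n = d_0 t$. All structure maps preserve the conjugacy class of
$g$.

The groups $HP_*(X)$ of a cyclic vector space $X$ are computed by the product
$(b,B)$-complex. A short exact sequence of cyclic vector spaces therefore gives
an exact hexagon. Moreover $HP_*(X)$ is an extension of $\varprojlim$ by
$\varprojlim^1$ of the groups $HC_*(X)$, taken along the periodicity operator $S$
\cite[\S 5.1]{Lod}. Hence $HP_*(X)=0$ if $S=0$, and an isomorphism on Hochschild
homology is also one on $HP_*$.

\begin{lem}\label{lem:mark}
Let $X$ be a cyclic vector space. Suppose that every $X_n$ carries linear
operators $\beta_i$, indexed by $i \in \mh Z/(n+1)$, such that
\begin{align}
\label{eq:M1} &\textstyle\sum_i \beta_i = 1, && \beta_{i+1} t = t \beta_i, \\
\label{eq:M2} &\beta_0 d_0 = d_0(\beta_0 + \beta_1), &&
\beta_0 d_i = d_i \beta_0 \quad (0<i<n).
\end{align}
Then $HP_*(X) = 0$.
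\end{lem}
\emph{Proof.}
Put $\lambda = (-1)^n t$, $N = \sum_{k=0}^n \lambda^k$ and
$b' = b - (-1)^n d_n$, so that $Nb = b'N$. The map $\beta_0 N$ goes from Connes'
complex $X/(1-\lambda)$ to $X$. It is a section of the projection, because
$\beta_0 N = \sum_k \lambda^k \beta_{-k}$. From \eqref{eq:M2} we get
$\beta_0 b' = b'\beta_0 + d_0\beta_1$, and from \eqref{eq:M1}
\[
(-1)^n d_n \beta_0 N = d_0 \beta_1 \lambda N = d_0 \beta_1 N .
\]
So $b \beta_0 N = \beta_0 b' N = \beta_0 N b$, and the section is a chain map.
Thus $HH_*(X) \to HC_*(X)$ is surjective, and $S=0$ by Connes' exact sequence.
$\qquad \Box$
\\[2mm]

Our $\beta_i$ will be multiplication operators. Then \eqref{eq:M1} and
\eqref{eq:M2} are identities between functions, such as
$\beta_0(d_0\bg) = \beta_0(\bg) + \beta_1(\bg)$, and it makes sense to say that
they hold at a given tuple. Here is one source of such functions. Suppose that
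for all $g$ in a conjugation invariant set we have numbers $B_g(x,y)$, for
$x,y \in \Gamma$, with
\begin{equation}\label{eq:cocycle}
\begin{gathered}
B_g(x,y) + B_g(y,z) = B_g(x,z), \qquad B_{aga^{-1}}(ax,ay) = B_g(x,y), \\
B_g(1,g) \geq 1 .
\end{gathered}
\end{equation}
Then $B_g(x,gx)$ does not depend on $x$, and the functions
\begin{equation}\label{eq:beta}
\beta_i(\bg) = B_g(x_i,x_{i+1}) \Big/ \sum_{j=0}^n B_g(x_j,x_{j+1})
\end{equation}
satisfy \eqref{eq:M1} and \eqref{eq:M2} at all tuples with product in that set.
\\[2mm]

Next we describe a class of functions that act on $C_n$. Imagine $n+1$ players,
where player $i$ sees only $g_i$. A \emph{protocol} is a binary decision tree,
possibly infinite, whose questions are of two kinds:
\begin{itemize}
\item is $\phi(g_i) = 1$, for a given map $\phi : \Gamma \to \{0,1\}$?
\item is $\phi(g_i) = \psi(g_j)$, for given $i \neq j$ and given maps $\phi,\psi$
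from $\Gamma$ to a countable set?
\end{itemize}
We call $m : \Gamma^{n+1} \to \mh C$ \emph{tame} if $|m|$ is bounded by a
polynomial in $L$, and there is a protocol in which every tuple reaches a leaf
after $O(\log L)$ questions and that leaf determines the value of $m$. Here and
below, implied constants may depend on $\Gamma$, its generators and $n$, but not
on the tuple.

\begin{lem}\label{lem:tame}
Multiplication by a tame function is a continuous operator on $C_n$.
\end{lem}
\emph{Proof.}
It suffices to prove estimates on $F_n$. A function of one variable that is
bounded by 1 has multiplier norm at most 1, for every $\|\cdot\|_s$. Let
$\epsilon(x)$ be independent random signs, indexed by the target of $\phi$ and
$\psi$. The indicator of $\phi(g_i) = \psi(g_j)$ is the expectation of
$\epsilon(\phi(g_i))\epsilon(\psi(g_j))$, so it has norm at most 1 as well. The
indicator of the opposite answer has norm at most 2. Hence the tuples that reach a
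given leaf of depth $k$ have an indicator of norm at most $2^k$.

For $r \geq 1$ let $\chi_r$ be the indicator of
$2^{r-1} \leq 1+\max_i |g_i| < 2^r$. Split its support according to the first $i$
with $1+|g_i| \geq 2^{r-1}$. Each part is a product set, which shows that
\[
\|\chi_r c\|_s \leq (n+1) 2^{-(r-1)k} \|c\|_{s+k} \qquad \text{for all } k \geq 0.
\]
The tuples in the support of $\chi_r$ reach only leaves of depth $O(r)$. There are
$2^{O(r)}$ such leaves, and the values of $m$ on these tuples are at most
$2^{O(r)}$. So $\|m\chi_r c\|_s \leq 2^{O(r)} \|\chi_r c\|_s$. For large $k$ the
sum over $r$ is bounded by a multiple of $\|c\|_{s+k}$. $\qquad \Box$
\\[2mm]

We will describe protocols in words. A \emph{round} is a sequence of
$O(\log L)$ questions, so boundedly many rounds again form a round. In one round a
player can announce an integer of size $O(L)$, or an element of $\Gamma$ of bounded
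length. An element of length $O(L)$ is \emph{held} by player $i$ if it is
determined by $g_i$ and the previous answers. An element is \emph{accessible} if it
is a product of boundedly many held elements, where the previous answers determine
who holds which factor. We fix a geodesic $[1,a]$ for every $a \in \Gamma$, and put
$[x,y] = x[1,x^{-1}y]$. Whoever holds $a$ also holds the vertices of $[1,a]$.

From now on, until the proof of Theorem \ref{thm:special}, $\Gamma$ is hyperbolic.
We use standard facts from \cite{GH} and \cite[Part III]{BH}. One of them is the
local-to-global principle: if the Gromov products at the corners of a broken
geodesic are at most $D$, and its segments are long enough in terms of $D$, then it
is a quasi-geodesic, and any geodesic between its ends passes the corners in their
order, at a distance bounded in terms of $D$.

\begin{lem}\label{lem:length}
In one round the players can rewrite an accessible element $y$ as a product of
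boundedly many held elements whose lengths add up to $|y|$, and announce these
lengths. In particular they can compute $|y|$, and for any announced $j \leq |y|$
the vertex at distance $j$ from $1$ on some geodesic from $1$ to $y$ becomes
accessible.
\end{lem}
\emph{Proof.}
Let $y = a_1 \cdots a_k$ with held factors. We use induction on $k$, the case
$k=1$ being clear.

First consider two adjacent factors $a,b$, and announce their lengths. Let $p_j$
and $q_j$ be the vertices at distance $j$ from 1 on $[1,a^{-1}]$ and $[1,b]$. There
is a constant $D_0$ such that $d(p_j,q_j) \leq D_0$ for all $j \leq (a^{-1}|b)_1$.
For a given $j$ the inequality $d(p_j,q_j) \leq D_0$ can be tested with boundedly
many questions, namely whether $p_j u = q_j$ for $|u| \leq D_0$. By binary search,
one round yields a $j$ that passes the test, such that $j+1$ fails it or
$j = \min(|a|,|b|)$. Then $j > (a^{-1}|b)_1 - 1$, and $u = p_j^{-1}q_j$ is known to
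all. Replace the two factors by
\[
a' = (a p_j) u, \qquad b' = q_j^{-1} b .
\]
These are held, $a'b' = ab$, and $(a'^{-1}|b')_1 \leq 1 + D_0/2$. Since $ap_j$ lies
on a geodesic from 1 to $a$, we also have $(x|a')_1 \leq (x|a)_1 + D_0$ for all
$x$.

Do this at every corner, from left to right. Afterwards all the Gromov products at
the corners are at most $D = 1+2D_0$. If some factor is too short for the
local-to-global principle, its holder announces it, a neighbour absorbs it, and we
apply the induction hypothesis. Otherwise there are $u_0 = 1,u_1,\ldots,u_k = 1$,
in a fixed ball around 1, with
\[
|y| = \sum_{i=1}^k |u_{i-1}^{-1} a_i u_i| .
\]
For any other choice of the $u_i$ the right side is at least $|y|$. The holder of
$a_i$ announces $|u^{-1}a_i u'|$ for all $u,u'$ in that ball. Now everyone can find
the first minimizing choice, and the $u_{i-1}^{-1}a_i u_i$ are the desired factors.
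$\qquad \Box$
\\[2mm]

A player can learn much more than a few distances.

\begin{lem}\label{lem:learn}
Fix $R$. Let $e,e'$ be held by the same player and let $y$ be accessible. After one
round this player knows $d(z,yz')$ for all $z$ within distance $R$ of $[1,e]$ and
all $z'$ within distance $R$ of $[1,e']$.
\end{lem}
\emph{Proof.}
Using Lemma \ref{lem:length}, find the vertex $p \in [1,e]$ at distance
$\lfloor (y|e)_1 \rfloor$ from 1, and then the vertex $p' \in [1,e']$ at distance
$\lfloor (y^{-1}p|e')_1 \rfloor$ from 1. Our player holds both. Compute
$d(p,yp')$.

In a tree, $p$ would be the point of $[1,e]$ nearest to $y$, and $yp'$ the point of
$y[1,e']$ nearest to $p$. These points would coincide or be the ends of the bridge
between the two segments. By the tree approximation of finite subsets of $\Gamma$,
there is a constant $c$ such that either $d(p,yp') \leq c$, or
\[
d(z,yz') \geq d(z,p) + d(p,yp') + d(p',z') - c
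\]
for all $z,z'$ as in the statement.

If $d(p,yp')$ is at most a suitable constant, the players find $u = p^{-1}yp'$ by
boundedly many applications of Lemma \ref{lem:length}. Then our player knows
$y = pup'^{-1}$ itself. Otherwise every geodesic from $z$ to $yz'$ passes at
bounded distance first from $p$ and then from $yp'$. So
\[
d(z,yz') = \min_{u,u'} \big( d(z,pu) + d(pu,yp'u') + d(p'u',z') \big),
\]
where $u,u'$ run through a fixed ball. The middle terms can be computed by Lemma
\ref{lem:length}, and our player knows the other terms. $\qquad \Box$
\\[2mm]

The group $\Gamma$ has only finitely many conjugacy classes of elements of finite
order. So there is a $k$ such that $g$ has finite order precisely when $g^k = 1$,
and by Lemma \ref{lem:length} the players can decide in one round which case they
are in. We construct the $\beta_i$ separately in the two cases.

\begin{prop}\label{prop:inf}
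There are tame functions $\beta_i$, supported on the tuples whose product has
infinite order, which satisfy \eqref{eq:M1} and \eqref{eq:M2} at all those tuples.
\end{prop}
\emph{Proof.}
Let $g$ have infinite order, and let $\ell$ be a geodesic line from its repelling to
its attracting fixed point. For $x \in \Gamma$ let $\ell(\pi(x))$ be a nearest point
of $\ell$, at distance $r(x)$ from $x$. Then
\begin{equation}\label{eq:proj}
d(x,\ell(\theta)) = r(x) + |\theta - \pi(x)| + O(1).
\end{equation}
If $|\pi(x)-\pi(y)|$ exceeds a constant, every geodesic from $x$ to $y$ passes within
$O(1)$ of $\ell(\theta)$ for all $\theta$ between $\pi(x)$ and $\pi(y)$. Put
$h = g^K$, and let $\tau$ be its stable length. Then $h\ell(\theta)$ is within $O(1)$
of $\ell(\theta+\tau)$. These errors depend neither on $g$ nor on $K$. The stable
lengths of elements of infinite order have a positive lower bound. So we can fix one
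$K$ for all $g$, such that $\tau$ is large compared with the errors in this
paragraph and the next.

We obtain $(h^{-1}x|hx)_x = r(x) + O(1)$. Hence, for a suitable constant $c_1$, the
set
\[
Y_g = \{ z \in \Gamma : (h^{-1}z|hz)_z \leq c_1 \}
\]
contains the vertices of $\ell$ and lies within $O(1)$ of $\ell$. It is
$g$-invariant. For $z \in Y_g$ put $\eta_z(x) = 1$ if $d(x,hz) < d(x,h^{-1}z)$, and
$\eta_z(x) = 0$ otherwise. By \eqref{eq:proj}
\[
d(x,h^{-1}z) - d(x,hz) = |\pi(x)-\pi(z)+\tau| - |\pi(x)-\pi(z)-\tau| + O(1).
\]
So there is a constant $c_2$ with
\begin{equation}\label{eq:step}
\eta_z(x) = \begin{cases} 1 & \text{if } \pi(x)-\pi(z) \geq c_2, \\
0 & \text{if } \pi(x)-\pi(z) \leq -c_2. \end{cases}
\end{equation}

Define
\begin{equation}\label{eq:B}
B_g(x,y) = \sum_{z \in Y_g} \big( \eta_z(y) - \eta_z(x) \big).
\end{equation}
By \eqref{eq:step} this sum has $O(1+d(x,y))$ nonzero terms. Its definition does not
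involve $\ell$, and the two identities in \eqref{eq:cocycle} are clear. Since
$\eta_z(gx) = \eta_{g^{-1}z}(x)$, the part of $B_g(x,gx)$ that comes from one
$\langle g \rangle$-orbit in $Y_g$ telescopes, and by \eqref{eq:step} it equals 1.
Thus $B_g(1,g)$ is the number of orbits, which is at least 1. Define the $\beta_i$ by
\eqref{eq:beta}. They are $O(L)$.

It remains to compute the integers $B_g(x_i,x_{i+1})$ in one round. By cyclic
symmetry it suffices to treat $B_g(1,g_0)$. The element $h$ is accessible. By Lemma
\ref{lem:length}, so is the vertex $p$ at distance $\lfloor (h^{-1}|h)_1 \rfloor$
from 1 on a geodesic from 1 to $h$. This geodesic passes within $O(1)$ of
$\ell(\pi(1))$, at distance $r(1)+O(1)$ from 1. Hence $p$ is within $O(1)$ of
$\ell(\pi(1))$.

If $z$ contributes to $B_g(1,g_0)$, then $\pi(z)$ is within $c_2$ of the interval
between $\pi(1)$ and $\pi(g_0)$. If that interval is long, $z$ is close to
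$[1,g_0]$, and if it is short, $z$ is close to $p$. So there is a constant $R$ such
that all contributing $z$ lie within distance $R$ of $p$ or of $[1,g_0]$.

Whether $z \in Y_g$, and if so the value of its term in \eqref{eq:B}, depends only
on the distances $d(z,h^j z)$, $d(1,h^j z)$ and $d(g_0,h^j z)$ with $|j| \leq 2$. For
the boundedly many $z$ with $d(z,p) \leq R$, the players compute these by Lemma
\ref{lem:length}. For all $z$ within distance $R$ of $[1,g_0]$, player 0 learns these
distances, and also $d(z,p)$, by Lemma \ref{lem:learn}. That player can then
announce the sum of the terms with $d(z,p) > R$. $\qquad \Box$
\\[2mm]

Now we turn to products of finite order. Call $\sigma_i = [x_i,x_{i+1}]$ the
\emph{sides} of $\bg$. A tuple with $n \geq 1$ is \emph{$R$-pinched} if there are
$0 \leq i < j \leq n$ and vertices $a \in \sigma_i$, $b \in \sigma_j$ with
$d(a,b) \leq R$ and $d(b,ga) \leq R$.

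\begin{lem}\label{lem:pinch}
Multiplication by the indicator of the $R$-pinched tuples is a continuous map
$C_n \to A_n$.
\end{lem}
\emph{Proof.}
Powers of $L$ can be absorbed in the tensor factors. So it suffices to find an $s$
such that, for finitely supported $f_k \geq 0$,
\begin{equation}\label{eq:sum}
\sum_{\bg \text{ $R$-pinched}} f_0(g_0) \cdots f_n(g_n) \leq
\mr{const} \cdot \|f_0\|_s \cdots \|f_n\|_s .
\end{equation}
There are boundedly many possibilities for $i$, $j$, $u = a^{-1}b$ and
$u' = b^{-1}ga$, so we may fix these. Cut $g_i = a'a''$ at $a$ and $g_j = b'b''$ at
$b$. Then
\[
a'' (g_{i+1} \cdots g_{j-1}) b' = u, \qquad
b'' (g_{j+1} \cdots g_n g_0 \cdots g_{i-1}) a' = u'.
\]
Let $\Phi$ and $\Phi'$ be the convolution products of the $f_k$ that correspond to
the two brackets, an empty product being the unit. Consider the following matrices,
indexed by $\Gamma \times \Gamma$:
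\begin{align*}
M(a',a'') &= f_i(a'a'')\, 1_{a' \in [1,a'a'']}, &
T(a'',b') &= \Phi(a''^{-1} u b'^{-1}), \\
M'(b',b'') &= f_j(b'b'')\, 1_{b' \in [1,b'b'']}, &
T'(b'',a') &= \Phi'(b''^{-1} u' a'^{-1}).
\end{align*}
Our part of the sum \eqref{eq:sum} is at most $\mr{tr}(MTM'T')$. The
Hilbert--Schmidt norms of $M$ and $M'$ are $\|f_i\|_{1/2}$ and $\|f_j\|_{1/2}$. Up to
permutations of rows and columns, $T$ and $T'$ are convolution operators. By
\eqref{eq:RD} the product of their operator norms is at most a constant times
$\prod_{k \neq i,j} \|f_k\|_{s_0}$. This proves \eqref{eq:sum}. $\qquad \Box$

\begin{prop}\label{prop:fin}
There are tame functions $\beta_i$ with values in $[0,1]$, supported on the tuples
whose product has finite order, which satisfy \eqref{eq:M1} at all those tuples. For
every $n \geq 1$ there is an $R$ such that they satisfy \eqref{eq:M2} at all those
tuples in $\Gamma^{n+1}$ that are not $R$-pinched.
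\end{prop}
\emph{Proof.}
Let $m_i$ be the minimum of the displacement $d(z,gz)$ over the vertices $z$ of
$\sigma_i$. We divide a unit of mass equally among the $i \in \{0,\ldots,n\}$ for
which $m_i$ is smallest, and we let $\beta_i$ be the share of $i$. Then \eqref{eq:M1}
holds. Lemma \ref{lem:learn}, applied to $e = e' = g_i$ and $y = x_i^{-1} g x_i$,
allows player $i$ to find and announce $m_i$. So the $\beta_i$ are tame. We need two
geometric facts.

(i) \emph{There are constants $\kappa_0 \leq \kappa_1 \leq \cdots$ such that
$\min_i m_i \leq \kappa_n$.}

We have $(x|g^2x)_{gx} \geq d(x,gx)/2 - O(1)$ for every $x$. For otherwise the
local-to-global principle would show that the orbit of $x$ is unbounded. By thinness
of triangles it follows that
\begin{equation}\label{eq:mid}
\text{the midpoint of } [x,gx] \text{ has displacement } O(1).
\end{equation}
The midpoint of $[1,g]$ is within $O(1)$ of one of $\sigma_0,\ldots,\sigma_n$, which
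gives (i).

(ii) \emph{For every $M$ there is an $R$ such that $\bg$ is $R$-pinched whenever
$m_i,m_j \leq M$ for some $0 \leq i<j \leq n$.}

Here we let the constants depend on $M$. Take $a \in \sigma_i$ and $b \in \sigma_j$
with displacement at most $M$. If $d(a,b)$ is at most a constant, we are done.
Otherwise let $w$ be the midpoint of $[a,b]$, which is far from $a$ and $b$. The
geodesics $[a,b]$ and $g[a,b]$ have close endpoints, so $w$ has displacement $O(1)$.
The point $w$ is within $O(1)$ of a point $w_1$ on the path from $a$ to $b$ along
$\sigma_i,\ldots,\sigma_j$. As $ga$ is close to $a$, it is also within $O(1)$ of a
point $w_2$ on the path from $b$ to $ga$ along $\sigma_j,\ldots,\sigma_{i+n+1}$.

The points $w_1,w_2$ do not both lie on $\sigma_j$, for then $b$ would lie between
them on that geodesic. Neither can we have $w_1 \in \sigma_i$ and
$w_2 \in \sigma_{i+n+1} = g\sigma_i$, for then $a$ would lie on $\sigma_i$ between
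$g^{-1}w_2$ and $w_1$, which are both close to $w$. So the indices of the sides
containing $w_1$ and $w_2$ are different modulo $n+1$. Replacing $w_2$ by
$g^{-1}w_2$ if necessary, we get points close to $w$ on two different sides among
$\sigma_0,\ldots,\sigma_n$. They have displacement $O(1)$, and (ii) follows.

Choose $\delta$ such that every vertex on a side of a geodesic triangle is within
$\delta$ of a vertex on another side. Apply (ii) with $M = \kappa_n + 2\delta$, and
suppose that $\bg$ is not $R$-pinched. Then exactly one index $k$ has $m_k \leq M$,
and $\beta_k(\bg) = 1$. For $i<n$ the tuple $d_i\bg$ has the same product and the same
sides as $\bg$, except that $\sigma_i$ and $\sigma_{i+1}$ are replaced by one side
within distance $\delta$ of their union. Consider the side of $d_i\bg$ that equals or
replaces $\sigma_k$. On all other sides of $d_i \bg$ the displacement exceeds
$M - 2\delta \geq \kappa_{n-1}$. By (i), this one side receives all the mass for
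$d_i\bg$. That is exactly \eqref{eq:M2}. $\qquad \Box$
\\[2mm]

The last preparation concerns group homology. For a finitely generated group $Z$, the
tuples $(y_0,\ldots,y_n) \in Z^{n+1}$, which we call simplices, span the standard
complex of $Z$. Its coinvariants $\mh C[Z \backslash Z^{\bullet+1}]$ compute
$H_*(Z;\mh C)$. The next result and its proof are due to Meyer \cite{Mey}.

\begin{lem}\label{lem:bar}
Suppose that $Z$ is hyperbolic, or acts properly and cocompactly by isometries on a
CAT(0) space. Complete $\mh C[Z \backslash Z^{\bullet+1}]$ with respect to the
$\ell^1$-norms weighted by all powers of $1+\mr{diam}\{y_0,\ldots,y_n\}$. The
inclusion in this completion is a chain homotopy equivalence.
\end{lem}
\emph{Proof.}
We may use normalized complexes, in which degenerate simplices vanish. Moving along
geodesics gives maps $f_r : Z \to Z$ for $r \in \mh N$ and a constant $c$, such that
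$f_0$ is constant 1, $f_r(y) = y$ for $r \geq c|y|$, and
\[
d(f_r y, f_{r+1} y) \leq c, \qquad d(f_r y, f_r y') \leq c\, d(y,y') + c .
\]
The sum of the prism operators between $f_r$ and $f_{r+1}$ is a contraction $H$ of the
augmented standard complex. It sends a simplex of diameter $D$ in the ball of radius
$\rho$ around 1 to $O(\rho+1)$ simplices of diameter $O(D+1)$ in a ball of radius
$O(\rho+1)$.

Define $Z$-equivariant maps $\varphi$ and $\psi$ by induction on the degree. In
degree 0 put $\varphi = 1$ and $\psi = 0$. On simplices $\sigma$ of positive degree
with $y_0 = 1$ put
\[
\varphi\sigma = H\varphi\partial\sigma, \qquad
\psi\sigma = \mr{cone}_1(\sigma - \varphi\sigma - \psi\partial\sigma),
\]
where $\mr{cone}_1$ inserts 1 as the first vertex. Then $\varphi$ is a chain map and
$\partial\psi + \psi\partial = 1-\varphi$. By induction, both maps send a simplex of
diameter $D$ to a chain whose $\ell^1$-norm is polynomially bounded in $D$ and whose
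simplices have diameter $O(D+1)$. So they extend to the completion. Moreover the
diameters of the simplices in $\varphi\sigma$ are bounded in terms of the degree
alone, and there are only finitely many such simplices modulo $Z$. Therefore $\varphi$
maps the completion into $\mh C[Z \backslash Z^{\bullet+1}]$, and it is the required
homotopy inverse. $\qquad \Box$
\\[2mm]

\emph{Proof of Theorem \ref{thm:main}.}
Add the functions $\beta_i$ of Propositions \ref{prop:inf} and \ref{prop:fin}. The sums
act on $C$ by Lemma \ref{lem:tame}. They preserve $A$ and $F$, since they are
polynomially bounded, and they satisfy \eqref{eq:M1}. On $F_n$, the two sides of each
identity in \eqref{eq:M2} differ by $d_i \circ e$, where $e$ is multiplication by a
bounded function supported on the $R$-pinched tuples. By Lemma \ref{lem:pinch}, $e$
maps $C_n$ continuously to $A_n$. So the same formula for the difference holds on
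$C_n$, and the difference takes values in $A_{n-1}$. Thus Lemma \ref{lem:mark} applies
to $C/A$, and
\begin{equation}\label{eq:AC}
HP_*(A) \to HP_*(C) \quad \text{is an isomorphism.}
\end{equation}

The cyclic vector spaces $F$ and $A$ split as
\[
F = F^{\infty} \oplus \bigoplus_{[\gamma]} F^{\gamma}, \qquad
A = A^{\infty} \oplus \bigoplus_{[\gamma]} A^{\gamma},
\]
according to whether the product $g$ has infinite order or lies in one of the finitely
many classes $[\gamma]$ of finite order. By Proposition \ref{prop:inf} and Lemma
\ref{lem:mark}, $HP_*(F^\infty) = HP_*(A^\infty) = 0$. It now suffices to show that
$F^\gamma \to A^\gamma$ is an isomorphism on Hochschild homology.

Put $Z = Z_\Gamma(\gamma)$. The formulas
\[
g_0 = y_n^{-1} \gamma y_0, \qquad g_i = y_{i-1}^{-1} y_i \quad (1 \leq i \leq n)
\]
identify the tuples with $g \in [\gamma]$ with $Z \backslash \Gamma^{n+1}$, in such a
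way that $d_i$ omits $y_i$. For every $M$ the set $\{z : d(z,\gamma z) \leq M\}$ is a
finite union of cosets $Zz$, because $z^{-1}\gamma z$ takes only finitely many values
on it. This has two consequences. First, a geodesic between two points of $Z$ has
bounded displacement, so it stays close to $Z$. Hence $Z$ is quasiconvex, and therefore
hyperbolic and undistorted. Second, \eqref{eq:mid} gives
$d(y,Z) \leq d(y,\gamma y)/2 + O(1)$. Conversely
$d(y,\gamma y) \leq 2d(y,Z) + |\gamma|$. So $L$ is comparable to
\[
1 + \mr{diam}\{y_0,\ldots,y_n\} + d(y_0,Z).
\]

Choose a $Z$-equivariant nearest point map $\rho : \Gamma \to Z$. Applied to all
vertices, it is a homotopy inverse to the inclusion
$\mh C[Z \backslash Z^{\bullet+1}] \to F^\gamma$. The homotopy is
\[
(y_0,\ldots,y_n) \mapsto \sum_i (-1)^i (y_0,\ldots,y_i,\rho y_i,\ldots,\rho y_n).
\]
Both maps increase $L$ by at most a constant factor. So they also give a homotopy
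equivalence between $A^\gamma$ and the completion in Lemma \ref{lem:bar}. By that lemma
$HH_*(F^\gamma) \to HH_*(A^\gamma)$ is an isomorphism. Together with \eqref{eq:AC} this
proves the first assertion.

Finally, Burghelea's theorem \cite{Bur} says that
$HC_j(F^\gamma) = \bigoplus_{k \geq 0} H_{j-2k}(Z;\mh C)$, with $S$ the evident
projection. The total complex homology of a hyperbolic group has finite dimension, and
\eqref{eq:value} follows. $\qquad \Box$
\\[2mm]

\emph{Proof of Corollary \ref{cor:main}.}
a) The periodic complex of $\mc S(\Gamma)$ consists of Fr\'echet spaces, and its homology
has finite dimension by \eqref{eq:value}. So its differentials have closed range, and the
continuous periodic cyclic cohomology is the dual of $HP_*(\mc S(\Gamma))$. For
$\mh C[\Gamma]$ we saw that $S=0$ on $HC_*(F^\infty)$, while the groups $HC_*(F^\gamma)$
have finite dimension and stabilize. Hence $HP^*(\mh C[\Gamma])$ is the dual of
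$HP_*(\mh C[\Gamma])$ as well. Now apply Theorem \ref{thm:main}.

b) Hyperbolic groups satisfy the Baum--Connes conjecture \cite{Laf,MY}. After tensoring
with $\mh C$, the equivariant Chern character \cite{BC} identifies the source of the
assembly map with the right side of \eqref{eq:value}. $\qquad \Box$
\\[2mm]

\emph{Proof of Theorem \ref{thm:special}.}
Let $G \supset \Gamma$ be the right-angled Artin group. We use the word length of $G$,
which on $\Gamma$ is equivalent to its own, and we allow the players to hold elements of
$G$. The group $G$ has rapid decay \cite{CR}, so $\Gamma$ has it too. For a standard
generator $v$, let $|y|_v$ be the number of letters $v^{\pm1}$ in a geodesic word for
$y$. Call $c$ a prefix of $y$ if $|y| = |c| + |c^{-1}y|$. We claim that the numbers
$|y|_v$ of an accessible element can be computed in one round.

First, two players can find the longest common prefix $c$ of held elements $a$ and $b$.
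Indeed, $|c|_v \geq k$ if and only if $a$ and $b$ both have at least $k$ letters
$v^{\pm1}$, and their shortest prefixes with $k$ such letters are equal. This can be
tested with boundedly many questions. Binary search yields all the $|c|_v$, and these
numbers single out $c$ among the prefixes of $a$, and among those of $b$.

Next suppose that the lengths of held elements $a_1,\ldots,a_k$ add up to the length of
their product, and that we append a held element $b$. For $j = k,k-1,\ldots,1$ we do the
following. The players announce which generators occur in the current
$a_{j+1},\ldots,a_k$. Let $U_j$ be the set of generators that commute with all of these
and differ from them. Let $b_j$ be the longest prefix of the current $b$ in
$\langle U_j \rangle$. The players find the longest common prefix $c$ of $a_j^{-1}$ and
$b_j$, and replace $a_j$ by $a_j c$ and $b$ by $c^{-1}b$.

This does not change the product, and the lengths of $a_1,\ldots,a_k$ still add up.
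After step $j$ no letter of $a_j$ can be moved by commutations next to an inverse letter
of $b$. The later steps remove from $b$ only letters that commute with, and differ from,
all generators in $a_j$, so they create no such pair. At the end the word
$a_1 \cdots a_k b$ is therefore geodesic. By induction on the number of factors, any
accessible element can be made geodesic in this way. The holders then announce their
numbers of letters $v^{\pm1}$, which proves the claim.

Let $T_v$ be the Bass--Serre tree of the splitting of $G$ with stable letter $v$, and let
$o$ be its base vertex. Then $d_v(x,y) := d(xo,yo)$ equals $|x^{-1}y|_v$. The translation
length of $g$ on $T_v$ is $\tau_v = \max(0,|g^2|_v - |g|_v)$. It is positive when $v$
occurs in a cyclically reduced conjugate of $g$. For $g \neq 1$ take the first $v$, in a
fixed order, with $\tau_v>0$. Let $B_g(x,y)$ be the signed distance from the projection
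of $xo$ to the projection of $yo$ on the oriented axis of $g$ in $T_v$. This satisfies
\eqref{eq:cocycle}. The distance from $xo$ to the axis is
$r(x) = (d_v(x,gx)-\tau_v)/2$, and
\[
|B_g(x,y)| = \max\big(0, \, d_v(x,y) - r(x) - r(y)\big).
\]
If this is nonzero, the sign of $B_g(x,y)$ is that of $d_v(x,gy) - d_v(gx,y)$. By the
claim the functions \eqref{eq:beta}, extended by zero, are tame, and so is the indicator
of $g \neq 1$.

By Lemma \ref{lem:tame}, $C$ splits into the cyclic subspaces supported on $g = 1$ and on
$g \neq 1$, just like $F$. By Lemma \ref{lem:mark}, the parts with $g \neq 1$ have no
periodic cyclic homology. The part of $C$ with $g=1$ equals that of $A$, because
\eqref{eq:RD} bounds
\[
\sum_{g_0 \cdots g_n = 1} |f_0(g_0) \cdots f_n(g_n)| = (|f_0| * \cdots * |f_n|)(1)
\]
by a constant times $\prod_i \|f_i\|_{s_0}$, and powers of $L$ can be absorbed in the
$f_i$. Its Hochschild complex is the completion in Lemma \ref{lem:bar}, for $Z = \Gamma$.
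So on the parts with $g=1$ the inclusion $F \to C$ is an isomorphism on Hochschild
homology, and hence on $HP_*$. By \cite{Bur} the result is the $\mh Z/2\mh Z$-graded
homology of $\Gamma$. $\qquad \Box$

\end{document}
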